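\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Non-uniqueness of minimal unstable laminations]{Non-uniqueness of minimal unstable laminations on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

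\begin{abstract}
Guelman and Martinchich proved that a discretization of a transitive Anosov flow which is not a suspension has only one minimal unstable lamination. They asked whether such results extend to the non-classical partially hyperbolic diffeomorphisms in dimension three. We show that uniqueness does not. For every $k\geq 2$ we construct a closed hyperbolic 3-manifold and a $C^1$-open set of partially hyperbolic diffeomorphisms, homotopic to the identity, with exactly $k$ minimal unstable laminations, all of them hyperbolic attractors. These maps are collapsed Anosov flows of transitive Anosov flows. Similar examples exist on Seifert manifolds. The main tool is a Dehn surgery for partially hyperbolic diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed 3-manifold $M$ is \emph{partially hyperbolic} when $Df$ leaves invariant three continuous line bundles $E^s$, $E^c$, $E^u$, where the first is uniformly contracted, the last is uniformly expanded and the second lies between them (see Section \ref{s.ph}). The bundle $E^u$ is tangent to a foliation $\W^u$, whose minimal sets are the \emph{minimal unstable laminations} of $f$. Each quasi-attractor contains one, so counting these laminations bounds the number of attractors.

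Their number is finite on a $C^1$-open and dense set \cite{CPS}, and Crovisier and Potrie \cite{CP} have recently described how they are placed in the quasi-attractors. Finding the number requires global information. It equals one on non-toral nilmanifolds \cite{HP1} and in the homotopy classes of Anosov maps of $\mathbb{T}^3$ \cite{Po}. Following \cite{BG1} and \cite{HU}, Guelman and Martinchich \cite{GM} proved that it also equals one for every \emph{discretized Anosov flow} $x\mapsto\varphi_{\tau(x)}(x)$ with $\varphi$ transitive and not orbit equivalent to a suspension. In this class a proper attractor can exist \cite{BG2}, but a second one cannot.

The introduction of \cite{GM} ends by asking whether uniqueness or finiteness holds for whole classes of the non-classical examples of \cite{BPP,BGP,BGHP}. These examples have since been gathered into the class of \emph{collapsed Anosov flows} \cite{BFP}. Here $f\circ h=h\circ\beta$, where $\beta$ is a self orbit equivalence of a topological Anosov flow and $h$ is a continuous map, homotopic to the identity, that sends orbits to curves tangent to $E^c$. The natural extension of \cite{GM} would give uniqueness whenever this flow is transitive and not a suspension. We prove that this extension is false.

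\subsection{Hyperbolic manifolds}

\begin{thmA}
For every $k\geq 2$ there are a closed hyperbolic 3-manifold $M$ and a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms of $M$, homotopic to the identity, that have exactly $k$ minimal unstable laminations. These laminations are topologically mixing hyperbolic attractors, and there is no other quasi-attractor. Each $C^2$ map in this set has exactly $k$ physical measures, whose basins cover almost all of $M$.
\end{thmA}

As far as we know, all previous three-dimensional examples with two attractors live on manifolds containing an incompressible torus. They come from a center direction that resembles a suspension, or from a non-transitive Anosov flow. Neither mechanism is present here:

\begin{cor}\label{c.caf}
The maps of Theorem A are collapsed Anosov flows of transitive Anosov flows that are not orbit equivalent to suspensions. None of their iterates is dynamically coherent.
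\end{cor}

On closed hyperbolic 3-manifolds uniqueness therefore holds for every dynamically coherent map, by \cite{BFFP} and \cite{GM}, and fails robustly without coherence. The examples are also accessible, by \cite{FU}.

\subsection{Seifert manifolds}

The same construction works in pseudo-Anosov isotopy classes like those of \cite{BGHP}.

\begin{thmB}
For every $k\geq 2$ there are a closed Seifert manifold with hyperbolic base and a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms that induce a pseudo-Anosov class on the base and satisfy the conclusions of Theorem A on laminations, quasi-attractors and physical measures.
\end{thmB}

In both theorems the manifold depends on $k$. We do not settle the finiteness part of the question of \cite{GM}. The theorems only show that there is no bound valid for all hyperbolic, or all Seifert, manifolds.

\subsection{The construction}

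We start on a torus bundle, with a map that has $2k$ attracting tori tangent to $E^c\oplus E^u$ and $2k$ repelling tori. This map is modelled on the example of Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU}; see also \cite{HP2}. Every second attracting torus carries Smale's derived from Anosov (DA) map \cite{Sm}, whose attractor avoids a disc around a source. We take a closed curve $\Gamma$ that crosses all the tori and passes through these discs. Dehn surgery on $\Gamma$ destroys the tori and leaves the $k$ attractors untouched.

Two things have to be proved. The first is that partial hyperbolicity survives the surgery when $\Gamma$ satisfies a sign condition (Proposition \ref{p.surgery}). The second is that this condition is compatible with $\Gamma$ passing through the discs (Proposition \ref{p.model}).

The surgery adapts the one that Goodman \cite{Go} introduced for Anosov flows. Salmoiraghi \cite{Sal} has a related surgery for bi-contact structures. The idea of separating transverse changes by long stretches of the old dynamics comes from \cite{BPP,BGP,BGHP}, where the manifold is not changed. Incoherent partially hyperbolic maps on hyperbolic manifolds were first obtained by other methods in \cite{BM}, where self orbit equivalences are realized by collapsed Anosov flows.

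\section{Preliminaries}

\subsection{Partial hyperbolicity and attractors}\label{s.ph}

Precisely, $f$ is partially hyperbolic if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles and $j\geq1$ such that
$$|Df^jv^s|<\min\{1,|Df^jv^c|\},\qquad \max\{1,|Df^jv^c|\}<|Df^jv^u|$$
for all unit vectors $v^s,v^c,v^u$ of the three bundles at any one point. This is a $C^1$-open condition. We write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. A \emph{quasi-attractor} is a chain recurrence class that is an intersection of trapping regions. Quasi-attractors are compact, pairwise disjoint and saturated by $\W^u$.

\begin{lemma}\label{l.count}
Let $f$ be partially hyperbolic, with distinct topologically mixing hyperbolic attractors $\Lambda_1,\dots,\Lambda_k$ on which $E^c$ is contracted. Assume that every leaf of $\W^u$ meets the union $U$ of their basins. Then for every $g$ that is $C^1$-close to $f$, the continuations of the $\Lambda_i$ are its only minimal unstable laminations and its only quasi-attractors. If $g$ is $C^2$, it has exactly $k$ physical measures, and their basins have full volume.
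\end{lemma}

\begin{proof}
By compactness there are $R>0$ and a compact set $Q\subset U$ whose interior meets every unstable arc of length $R$. This persists for $g$, and $Q$ remains in the basins of the continuations, which we still call $\Lambda_i$. For all $z$ and $j$ the leaf $\W^u(g^{-j}z)$ meets $Q$, so $\W^u(z)$ meets $g^j(Q)$. Hence the closure of $\W^u(z)$ meets some $\Lambda_i$. Each $\Lambda_i$ is a minimal unstable lamination, because unstable leaves are dense in a mixing hyperbolic attractor. So every non-empty compact saturated set contains some $\Lambda_i$, which gives the first claim.

Every unstable arc of length $R$ contains a subarc of definite length inside the basins. If $g$ is $C^2$, bounded distortion shows that the complement of the basins has no density point in any unstable leaf. It has zero volume by absolute continuity of $\W^u$. Almost every point in the basin of $\Lambda_i$ is generic for its SRB measure \cite{Bo}.
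\end{proof}

We use two known criteria to recognize partial hyperbolicity.

\begin{thm}[Sacker--Sell \cite{SS}]\label{t.ss}
Consider a linear flow on a vector bundle $E$ over a flow on a compact metric space. Let $E^+$ and $E^-$ be the sets of vectors with bounded forward and bounded backward orbit. Assume that $E^+\cap E^-$ is the zero section, and that the fibers of $E^+$ have one and the same dimension over all minimal sets. Then $E=E^+\oplus E^-$ is a continuous splitting, with $E^+$ uniformly exponentially contracted in the future and $E^-$ in the past.
\end{thm}

\begin{thm}[Bochi--Gourmelon \cite{BoG}]\label{t.bg}
Let $f$ be a diffeomorphism of a closed manifold. Assume that there are $C,\xi>0$ with $\|\wedge^2Df^j\|\leq Ce^{-\xi j}\|Df^j\|^2$ at all points and for all $j\geq0$. Then $f$ has a dominated splitting whose dominating bundle has dimension one.
\end{thm}

If $\|Df^j\|$ also grows exponentially, uniformly in the point, the dominating bundle is uniformly expanded. So a diffeomorphism of a 3-manifold is partially hyperbolic as soon as both estimates hold for $f$ and for $f^{-1}$.

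\subsection{Fibered flows and surgery}\label{s.surg}

A \emph{fibered flow} is a smooth flow $\varphi_t$ on a closed 4-manifold $W$, together with a fibration $W\to\R/\tau\Z$ with connected fibers under which $\varphi_t$ projects to the translation by $t$. Its \emph{return map} is the restriction of $\varphi_\tau$ to the fiber over $0$. Let $E$ be the bundle tangent to the fibers and $\Phi_t=D\varphi_t|_E$.

We call $\varphi$ partially hyperbolic if its return map is. Then $E=E^s\oplus E^c\oplus E^u$, and every fiber is foliated by unstable leaves. We denote by $\Pi^s$ and $\Pi^u$ the projections onto $E^s$ and $E^u$ given by this splitting.

\begin{definition}
Let $V$ be a solid torus with core $\Gamma$, parametrized by $\theta\in\R/\Theta\Z$. Suppose that $V\times\R/\tau\Z$ is embedded in $W$ compatibly with the fibration. We say that $\Gamma$ is a \emph{stationary curve} if the generator of the flow is $Z+\partial_t$ on this set, where $Z$ is a vector field on $V$, independent of $t$ and nowhere tangent to $\Gamma$.
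\end{definition}

For $X\subset V$ write $\widehat X=X\times\R/\tau\Z$. Fix a 1-form $\omega$ along $\Gamma$ whose kernel is spanned by $Z$ and $\partial_\theta$.

\begin{definition}
A stationary curve of a partially hyperbolic fibered flow is \emph{positive} if
\begin{equation}\label{e.pos}
\omega(\Pi^u\partial_\theta)>0>\omega(\Pi^s\partial_\theta)\qquad\text{at every point of }\widehat\Gamma .
\end{equation}
\end{definition}

Choose an annulus $\cA\subset V$ transverse to $Z$, with coordinates $(r,\theta)$ such that $\Gamma=\{r=0\}$ and $\omega(\partial_r)=1$ on $\Gamma$. Flowing $\cA$ by $Z$ gives coordinates $(r,\theta,s)$ near $\Gamma$, with $Z=\partial_s$ and with $dr=\omega$ along $\Gamma$. Put $\cA_\rho=\{|r|\leq\rho,\ s=0\}$.

Fix a smooth function $\sigma$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\sigma'>0$ on $(-1,1)$. For an integer $n\geq1$ and a small $\rho>0$ let
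$$D(r,\theta)=\big(r,\ \theta+n\Theta\,\sigma(r/\rho)\big).$$
This Dehn twist of $\cA$ is supported in $\cA_\rho$. Cut $V$ along $\cA$, and glue each point $z$ of the side $s\leq0$ to the point $D(z)$ of the side $s\geq0$. The flow coordinates make the result a smooth solid torus on which $Z$ is smooth.

Doing this in every fiber gives a new fibered flow $\varphi'$, which we say is \emph{obtained by surgery}. An orbit of $\varphi'$ follows $\varphi$, except that it jumps by $D$ each time it crosses $\widehat\cA_\rho$. The fiber changes by a Dehn surgery on $\Gamma$. Its new meridian is the old one plus $n$ times a boundary component of $\cA$.

\subsection{The model}\label{s.model}

Fix $k\geq2$ and $A\in SL(2,\Z)$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Put $\tau=\log\lambda$. Take linear coordinates $p=(x,y)$ on $\R^2$ in which $A=\mathrm{diag}(\lambda,\lambda^{-1})$. Let $\cL$ be the integer lattice and $\cL_t=\mathrm{diag}(e^t,e^{-t})\cL$, so that $\cL_{t+\tau}=\cL_t$. After scaling the coordinates, all non-zero vectors of all $\cL_t$ have length greater than $10$.

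Let $B=\mathrm{diag}(\mu,\mu^{-1})$ be either $A$ or $\Id$. Define $W$ as the quotient of the space of triples $(p,\theta,t)\in\R^2\times\R\times\R$ by
$$p\sim p+q\quad(q\in\cL_t),\qquad (p,\theta)\sim(Bp,\theta+4k),\qquad t\sim t+\tau .$$
It fibers over the $t$-circle, and the fiber $N$ is the torus bundle with monodromy $B$. We use $0\leq\theta\leq4k$ as a fundamental domain.

Let $\psi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, with $\psi'<0$ on $(1,4)$. With $o=(0,-\frac12)$, put
$$P_0(p)=\tfrac32\big(y+\tfrac12\big)\,\psi(|p-o|^2),\qquad P(p,t)=\sum_{q\in\cL_t}P_0(p-q).$$
The terms of the sum have disjoint supports, $P_y\leq\frac32$, and $P(0,t)=\frac34$. Let $C_0$ be a bound for $|P|$, $|P_x|$ and $1+|P_y|$, and put $\nu=C_0+2$. The \emph{model} is the fibered flow given by $\dot t=1$ and
\begin{equation}\label{e.model}
\begin{aligned}
\dot x&=x+a(\theta),\\
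\dot y&=Y:=-y+b(\theta)+\chi(\theta)P(p,t),\\
\dot\theta&=G(\theta):=\tfrac{\nu}{\pi}\sin\pi\theta .
\end{aligned}
\end{equation}
The smooth functions $a,b,\chi$ depend on parameters $\theta_*\in(\frac12,1)$ and $\eps>0$, and are chosen as follows.

\begin{itemize}
\item[(M1)] On $[0,2]$, the functions $\chi$ and $b$ are even about $\theta=1$ and $a$ is odd about $\theta=1$. On $[0,1]$:
\begin{itemize}
\item $\chi$ is non-decreasing, vanishes near $0$ and equals $1$ on $[\frac12,1]$;
\item $b'>C_0\chi'$ on $[0,1)$, $\ b(\frac12)\geq-\frac58$ and $b(1)=-\frac12$;
\item $a=\eps a_0$, where $a_0$ is non-increasing, equals $1$ on $[0,\theta_*]$, and has $a_0(1)=0$ and $a_0'(1)<0$.
\end{itemize}
The same functions are repeated on each $[4j,4j+2]$, $0\leq j<k$.
\item[(M2)] On $[2,4]$ we have $\chi=0$ and $b<0$, with $b'<0$ on $[2,3)$ and $b'>0$ on $(3,4]$. The function $a$ is non-decreasing, with $a(3)=0$ and $a'(3)>0$. The translated conditions hold on each $[4j+2,4j+4]$.
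\end{itemize}
The choices in (M1) are made in the order $\chi$, $b$, $\theta_*$, $a_0$, $\eps$. Condition (M2) prescribes only signs. We can therefore also arrange that $a(\theta+4k)=\mu a(\theta)$ and $b(\theta+4k)=\mu^{-1}b(\theta)$ near $\theta=0$. Since lattice points move by $\dot q=(q_x,-q_y)$, the equations then define a flow on $W$.

For $d\geq1$ we denote by $W_d$ the finite cover of $W$ obtained by dividing by $d\cL_t$ in place of $\cL_t$, with the same function $P$. Its fiber is again diffeomorphic to $N$, by $p\mapsto p/d$.

The levels where $\theta$ is an integer are invariant, and we call them the even and odd \emph{tori}. All other orbits go from an even torus to an adjacent odd one. On the tori $\theta\equiv3\pmod 4$ the return map is an affine Anosov map. On the tori $\theta\equiv1\pmod4$ it is a DA map. Indeed, near $o+q$ and in the coordinates $(x_1,y_1)=p-o-q$ the flow there is
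\begin{equation}\label{e.da}
\dot x_1=x_1,\qquad \dot y_1=\big(\tfrac32\psi(x_1^2+y_1^2)-1\big)y_1 ,
\end{equation}
so the points $o+q$ are sources. The following is classical \cite{Sm}. We recall the argument because there are $d^2$ sources.

\begin{lemma}\label{l.da}
In $W_d$, the return map has a topologically mixing hyperbolic attractor $\Lambda$ in each torus $\theta\equiv1\pmod4$, with one-dimensional unstable manifolds. It attracts all points of this torus except the sources, and its orbit under the flow avoids the disc $|p-o|\leq1$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the complement, in the torus, of the unstable sets of the sources. It is an attracting set. On the disc $\{\psi\geq\frac23\}$ around a source, \eqref{e.da} strictly increases the distance to the source, except at the source and at two fixed points on the boundary. So the disc minus these two points lies in the unstable set of the source. At the two points, and outside these discs, $Y_y<0$. Thus $\Lambda$ is hyperbolic, and its stable direction inside the torus is $\partial_y$. The direction normal to the torus is contracted as well.

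Inside the torus, the stable manifolds of points of $\Lambda$ are open intervals in the lines tangent to $\partial_y$, and they partition the complement of the sources. Each such line contains at most one source. So each stable manifold contains a half-line, which is dense and crosses every unstable arc. Hence any two periodic points of $\Lambda$ are homoclinically related, and by the spectral decomposition $\Lambda$ is a single mixing basic set.
\end{proof}

Finally, let $\Gamma=\{p=0\}$ and $\Theta=4k$. Near $\Gamma$ the right-hand side of \eqref{e.model} is a vector field $Z=(a,Y,G)$ independent of $t$. The function $a$ vanishes only at odd integers. On $\Gamma$ we have $Y=\frac14$ for $\theta\equiv1$ and $Y<0$ for $\theta\equiv3\pmod 4$. So $\Gamma$ is stationary, and the vector $(a,Y)$ makes $k$ counterclockwise turns along it. We take
$$\omega=a\,dy-Y\,dx,\qquad \cA=\{(r\,e(\theta),\theta)\},$$
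where $e(\theta)\in\R^2$ is smooth and satisfies $\omega(e)=1$ and $e(\theta+4k)=Be(\theta)$.

\section{Proof of Theorem A and Theorem B}\label{s.main}

Both theorems follow from the next two statements. The first applies to any fibered flow.

\begin{prop}\label{p.surgery}
Let $\Gamma$ be a positive stationary curve of a partially hyperbolic fibered flow $\varphi$, and let $n\geq1$. There is $T_0>1$ with the following property. Lift $\varphi$ to a fibered flow on a finite cover to which $\widehat V$ lifts homeomorphically, fix one lift of $\widehat V$, and assume that in this cover
\begin{equation}\label{e.noreturn}
\varphi_t(\widehat\Gamma)\cap\widehat\Gamma=\emptyset\qquad\text{for }0<t\leq T_0 .
\end{equation}
Then for all small $\rho$ the flow $\varphi'$ obtained by surgery on the cover satisfies:
\begin{enumerate}
\item Two crossings of $\widehat\cA_\rho$ by one orbit are more than $T_0$ apart in time.
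\item $\varphi'$ is partially hyperbolic.
\item If some orbit through an unstable leaf $\ell$ of $\varphi'$ crosses $\widehat\cA_\rho$, then the values of $\theta$ at which orbits through $\ell$ leave $\widehat\cA_\rho$ contain an interval of length $\frac34\Theta$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p.model}
If $\theta_*$ is close to $1$ and then $\eps$ is small, the model is partially hyperbolic and $\Gamma$ is positive. The bundle $E^u$ is transverse to the even tori and tangent to the odd ones. It is spanned by $\partial_x$ on the tori $\theta\equiv3\pmod4$.
\end{prop}

\begin{proof}[Proof of Theorems A and B assuming Propositions \ref{p.surgery} and \ref{p.model}]
Fix a model as in Proposition \ref{p.model}, an integer $n\geq1$, and the corresponding $T_0$.

\emph{Step 1: the surgery can be performed.} Consider a solution of \eqref{e.model}, with values in $\R^2\times[0,4k]$, that starts at $p=0$. It never returns to $p=0$. Indeed, if $\theta$ is not an odd integer then $a$ keeps a strict sign along the solution, so $x\neq0$ at all later times. If $\theta$ is an odd integer then $x\equiv0$, and $\dot y$ takes the same non-zero value whenever $y=0$, so $y$ cannot vanish twice.

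Up to time $T_0$ these solutions stay in a bounded set. Hence \eqref{e.noreturn} holds in $W_d$ for large $d$. Fix such a $d$ and a small $\rho$. Proposition \ref{p.surgery} gives a partially hyperbolic flow $\varphi'$. Let $f:M\to M$ be its return map.

The orbits of the $k$ attractors of Lemma \ref{l.da} stay away from $\widehat\cA_\rho$. So they give $k$ mixing hyperbolic attractors of $f$, on which $E^c$ is contracted.

\emph{Step 2: every unstable leaf meets one of their basins.} Let $X$ be the union of the unstable leaves of $\varphi'$ that miss all $k$ basins. It is compact and invariant.

Suppose that $X$ meets $\widehat\cA_\rho$. Since $\frac34\Theta=3k>4$, item (3) gives an orbit in $X$ that leaves $\widehat\cA_\rho$ in a torus $\theta\equiv1\pmod4$. In this torus all points of $\cA_\rho$ are at distance $\frac12+O(\rho)$ from $o$. By \eqref{e.da}, the logarithm of the distance to $o$ grows at rate at least $\frac12$ on the disc $|p-o|\leq1$. After a time $O(\rho)$ the orbit has thus left, for good, a disc around $o$ that contains the trace of $\cA_\rho$. By item (1) it has no time to cross $\widehat\cA_\rho$ again. It therefore follows $\varphi$ forever and converges to an attractor by Lemma \ref{l.da}. This contradicts the definition of $X$.

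So $X$ misses $\widehat\cA_\rho$, and $\varphi'=\varphi$ near $X$. Dominated splittings are unique, so the two flows have the same unstable bundle over $X$. Thus $X$ is invariant under $\varphi$ and saturated by its unstable leaves.

Suppose that $X\neq\emptyset$. As $E^u$ is transverse to the even tori, $X$ contains a point outside them. Its orbit accumulates on an odd torus, so $X$ contains an unstable leaf of that torus. If $\theta\equiv3\pmod 4$, this leaf is dense in the torus and $X$ meets $\widehat\Gamma$. If $\theta\equiv1\pmod 4$, the leaf contains a point that is not a source, and this point converges to an attractor. Both cases are impossible, so $X=\emptyset$.

Lemma \ref{l.count} now applies to $f$ and to each of its positive iterates.

\emph{Step 3: the manifold.} On the boundary of a tube around $\Gamma\subset N$, let $\mathfrak m$ be the counterclockwise meridian. Let $\mathfrak l$ be the longitude given by the direction $\partial_x$, oriented by increasing $\theta$. The vector $e$ points to the left of $(a,Y)$ and turns $k$ times. So a boundary component of $\cA$ represents $\mathfrak l+k\mathfrak m$.

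The new meridian runs along the side $s\geq0$ of $\cA$ from $r=-\rho$ to $r=\rho$, following the twist, and comes back along the other side. It is therefore
\begin{equation}\label{e.slope}
\mathfrak m+n(\mathfrak l+k\mathfrak m)=(1+nk)\,\mathfrak m+n\,\mathfrak l ,
\end{equation}
and $M$ is the Dehn filling of $N\setminus\Gamma$ with this slope.

Take $B=A$. Then $N\setminus\Gamma$ is a once-punctured torus bundle with Anosov monodromy, so it is hyperbolic \cite{Th2}. The slopes \eqref{e.slope} are distinct for distinct $n$. By the hyperbolic Dehn surgery theorem \cite{Th1}, $M$ is hyperbolic for large $n$. By Mostow rigidity some positive iterate of $f$ is homotopic to the identity. A small $C^1$-neighborhood of this iterate proves Theorem A.

Take $B=\Id$. Then $N\setminus\Gamma=(\mathbb T^2\setminus\{0\})\times S^1$. So $M$ is Seifert fibered over the torus with one cone point of order $1+nk$, which is a hyperbolic orbifold. Outside the surgery region, the fibration over the $t$-circle has monodromy $A\times\Id$. Hence $f$ induces on the base the pseudo-Anosov class defined by $A$. This proves Theorem B.
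\end{proof}

\begin{proof}[Proof of Corollary \ref{c.caf}]
Every partially hyperbolic diffeomorphism of a closed hyperbolic 3-manifold is a collapsed Anosov flow \cite[Theorem B]{FP}. Since $M$ is atoroidal, its topological Anosov flows are transitive \cite{Mo} and are not suspensions. By \cite{Sh} they are orbit equivalent to Anosov flows.

If an iterate were dynamically coherent, a further iterate would be a discretized Anosov flow \cite[Theorem B]{BFFP}. By \cite[Theorem A]{GM} the foliation $\W^u$ would have only one minimal set.
\end{proof}

\section{Proof of Proposition \ref{p.surgery}}

Fix a flow box $\{|r|\leq\rho_0,\ |s|\leq\delta\}$, with $\delta<1$, so small that
$$dr(\Pi^u\partial_\theta)>0>dr(\Pi^s\partial_\theta)$$
on it for all $t$. Choose a metric on $E$ for which $\partial_r,\partial_\theta,\partial_s$ are orthonormal on the box. The constants below are chosen on $W$ and do not depend on $\rho$. They remain valid on every cover.

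\subsection{One jump}

In this subsection $z\in\widehat\cA_\rho$. Let $I_z:E_z\to E_{D(z)}$ be the isometry that preserves the frame $\partial_r,\partial_\theta,\partial_s$. When an orbit crosses at $z$, vectors are transformed by
$$S_zv=I_zv+m\,dr(v)\,\partial_\theta,\qquad m=\frac{n\Theta}{\rho}\,\sigma'(r/\rho)\geq0 .$$
In particular $1\leq\|S_z\|\leq1+m$. Consider the cones
$$\cC(\kappa)=\{v\in E:\ |v-\Pi^uv|\leq\kappa|\Pi^uv|\}.$$

\begin{lemma}\label{l.jump}
There are $c,\kappa_0>0$ such that, for all small $\rho$,
$$|\Pi^uS_zv|\geq c\,\|S_z\|\,|v|\qquad\text{for all }z\in\widehat\cA_\rho\text{ and }v\in\cC_z(\kappa_0).$$
\end{lemma}

\begin{proof}
On the box, let $u$ be the unit section of $E^u$ with $dr(u)>0$, and write $\Pi^uv=\alpha(v)u$. Then $\alpha(\partial_\theta)>0$. We have
$$\alpha(S_zu)=\alpha(I_zu)+m\,dr(u)\,\alpha(\partial_\theta),$$
where $\alpha$ is taken at $D(z)$ and $u$ at $z$. The first term is bounded in absolute value by a constant $C$. The second is at least $c_0m$ for a constant $c_0>0$.

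If $m\geq2C/c_0$, the sum is at least $c_0m/2$. Otherwise $\sigma'(r/\rho)=O(\rho)$. Since $\sigma'>0$ on $(-1,1)$, the value $\sigma(r/\rho)$ is then close to $0$ or to $1$, uniformly as $\rho\to0$. So $D(z)$ is close to $z$, and $\alpha(I_zu)\geq\frac12$.

In both cases $\alpha(S_zu)\geq c'(1+m)$ for a constant $c'>0$. Adding to $u$ a vector of norm at most $\kappa_0$ changes $\alpha(S_zu)$ by at most $C\kappa_0(1+m)$. The lemma follows for small $\kappa_0$.
\end{proof}

We take $\kappa_0$ so small that $|dr(v)|/|v|$ is bounded away from zero on $\cC(\kappa_0)$ throughout the box. By the lemma, $S_z\cC(\kappa_0)\subset\cC(\kappa_1)$ with $\kappa_1=1+1/c$.

The inverse jump is $v\mapsto I_z^{-1}v-m\,dr(v)\partial_\theta$. The minus sign is compensated by $dr(\Pi^s\partial_\theta)<0$. So the same lemma holds for $S_z^{-1}$, with $E^s$ in place of $E^u$. This is the reason for the opposite signs in \eqref{e.pos}.

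\subsection{Many jumps}

The argument is a version of the avalanche principle of \cite{GS}. By partial hyperbolicity there are $c_1,\xi>0$ such that, for all $t\geq0$ and $v\in\cC(\kappa_1)$,
\begin{equation}\label{e.old}
\|\Phi_t\|\geq c_1e^{\xi t},\qquad \|\wedge^2\Phi_t\|\leq c_1^{-1}e^{-\xi t}\|\Phi_t\|^2,\qquad |\Phi_tv|\geq c_1\|\Phi_t\||v| .
\end{equation}
Take $T_0$ so large that $\Phi_t\cC(\kappa_1)\subset\cC(\kappa_0)$ for $t\geq T_0-1$. We will increase it once more below.

Assume \eqref{e.noreturn}. For small $\rho$, no orbit of $\varphi$ starting on $\widehat\cA_\rho$ returns to it within time $T_0$. For times up to $\delta$ this follows from the flow box, and for the remaining times from \eqref{e.noreturn} and compactness. This proves (1).

Along an orbit segment of $\varphi'$ with duration $t$ and $j$ crossings, the derivative is
$$\Phi'_t=\Phi_{t_j}S_j\Phi_{t_{j-1}}\cdots S_1\Phi_{t_0},$$
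where $t_0+\dots+t_j=t$ and $t_1,\dots,t_{j-1}>T_0$. In particular $j\leq1+t/T_0$. A vector that starts in $E^u$ lies in $\cC(\kappa_0)$ before each jump and in $\cC(\kappa_1)$ after it. Lemma \ref{l.jump} and \eqref{e.old} give
$$\|\Phi'_t\|\geq c^jc_1^{j+1}\prod_{i=1}^j\|S_i\|\prod_{i=0}^j\|\Phi_{t_i}\| .$$
On the other hand,
$$\|\wedge^2\Phi'_t\|\leq c_1^{-j-1}e^{-\xi t}\prod_{i=1}^j\|S_i\|^2\prod_{i=0}^j\|\Phi_{t_i}\|^2 .$$
Hence there is $c_2\in(0,1)$, depending only on $c$ and $c_1$, such that
$$\|\Phi'_t\|\geq c_2^{j+1}e^{\xi t},\qquad \|\wedge^2\Phi'_t\|\leq c_2^{-j-1}e^{-\xi t}\|\Phi'_t\|^2 .$$
If $T_0\geq 2|\log c_2|/\xi$, these are uniform exponential estimates with rate $\xi/2$. For $T_0$ large the same estimates hold for the reversed flow, using $E^s$.

Once $\rho$ is fixed, the old norm is uniformly equivalent to a continuous norm on the new manifold. Theorem \ref{t.bg} and the comment after it prove (2).

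\subsection{Unstable leaves near the annulus}

Let $z$ be a point of the region
$$\mathcal R=\{|r|\leq\rho,\ -\delta\leq s<0\}.$$
By (1), its orbit made no jump during the preceding time $T_0-1$. We claim that the unstable direction of $\varphi'$ at $z$ lies in $\cC(\kappa_0)$.

There are points arbitrarily far in the past of $z$ whose cone $\cC(\kappa_1)$ is carried into $\cC_z(\kappa_0)$. If the past contains infinitely many jumps, take points just after a jump. Otherwise take any point far enough back. Each of these cones contains a vector making a definite angle with the center-stable plane of $\varphi'$. By domination the images of these vectors converge, in direction, to the unstable direction at $z$. This proves the claim.

Now let $\ell$ be as in (3). After flowing $\ell$, we may assume that it contains a point of $\mathcal R$ with $s=-\delta/2$. By the claim, $r$ varies along $\ell\cap\mathcal R$ at a speed bounded below independently of $\rho$. For small $\rho$ the leaf therefore contains an arc in $\mathcal R$, of length $O(\rho)$, along which $r$ goes from $-\rho$ to $\rho$.

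A point $(r,\theta,s)$ of this arc leaves $\widehat\cA_\rho$ with coordinate $\theta+n\Theta\sigma(r/\rho)$. This quantity varies continuously along the arc, by a total of $n\Theta+O(\rho)$. This proves (3). \qed

\section{Proof of Proposition \ref{p.model}}

\subsection{The linearized equation}

Each slab $j\leq\theta\leq j+1$ is invariant. Translating $\theta$ and changing the signs of some of $x,y,\theta$, we bring it to $0\leq\theta\leq1$, with the same function $G$. There are two cases:
\begin{itemize}
\item[(I)] The slab is adjacent to a torus $\theta\equiv1\pmod4$, and (M1) holds. The function $P$ may have been reflected in $x$, which does not affect its bounds or its value at $p=0$.
\item[(II)] The slab is adjacent to a torus $\theta\equiv3\pmod4$. Then $\chi=0$ and $b>0$, with $b'>0$ on $[0,1)$. The function $a$ is non-increasing, with $a(1)=0$ and $a'(1)<0$.
\end{itemize}
In both cases $a$ and $Y_\theta$ are positive for $\theta<1$. Moreover $-C_0\leq Y_y\leq\frac12$, and $Y_y=-1$ near $\theta=0$.

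Write vectors of $E$ as $(\delta x,\delta y,\delta\theta)$. In integrals over time, all functions are evaluated along the orbit of the point considered. Put
$$\eta=\int_{-\infty}^0\exp\Big(\int_t^0(Y_y-1)\Big)Y_x\,dt .$$
Then $|\eta|\leq2C_0$, and $\dot\eta=(Y_y-1)\eta+Y_x$ along orbits. In case (II), $\eta=0$. We replace $\delta y$ by $\delta\tilde y=\delta y-\eta\,\delta x$, which changes norms by a bounded factor and keeps $\partial_\theta=(0,0,1)$. The linearized equation becomes
\begin{equation}\label{e.lin}
\dot{\delta x}=\delta x+a'\delta\theta,\qquad \dot{\delta\tilde y}=Y_y\,\delta\tilde y+h\,\delta\theta,\qquad \dot{\delta\theta}=G'\delta\theta,
\end{equation}
where $h=Y_\theta-\eta a'$. Along $\widehat\Gamma$ we have, up to the sign introduced by the reflections,
$$\omega=a\,\delta\tilde y-\tilde Y\delta x,\qquad\text{where }\tilde Y=Y-\eta a .$$

Let $J(t)=\exp\int_0^tG'$ and $K(t)=\exp(-\int_0^tY_y)$. By \eqref{e.lin},
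\begin{equation}\label{e.int}
\frac{d}{dt}(e^{-t}\delta x)=e^{-t}Ja'\,\delta\theta(0),\qquad \frac{d}{dt}(K\delta\tilde y)=KJh\,\delta\theta(0).
\end{equation}
Define
\begin{align*}
v^-&=\int_{-\infty}^0e^{-t}Ja'\,dt,& w^-&=\int_{-\infty}^0KJh\,dt&&\text{for }\theta<1,\\
v^+&=-\int_0^\infty e^{-t}Ja'\,dt,& w^+&=-\int_0^\infty KJh\,dt&&\text{for }\theta>0 .
\end{align*}
These integrals converge. Indeed, in the stated ranges $J(t)$ is comparable to $e^{-\nu|t|}$, while $K(t)\leq e^{C_0|t|}$ and $\nu=C_0+2$.

\subsection{The signs}

The next lemma is the point of the construction. To pass through the disc around the source, $\Gamma$ must have $Y<0$ on part of a slab of type (I), and there the terms in the second inequality of (b) have opposite signs. We make the good term win by delaying the decrease of $a$.

\begin{lemma}\label{l.signs}
If $\theta_*$ is close to $1$ and then $\eps$ is small, the following hold.
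\begin{enumerate}
\item[(a)] $v^-\leq0<v^+$, $\ w^->0$ and $w^+<w^-$, wherever these are defined.
\item[(b)] On $\widehat\Gamma$ we have $aw^--\tilde Yv^->0$ for $\theta<1$, and $aw^+-\tilde Yv^+<0$ for $\theta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The signs of $v^\pm$ follow from $a'\leq0$ and $a'(1)<0$. In case (II) we have $h=b'$, so $w^+\leq0<w^-$, and $\tilde Y=b>0$ on $\widehat\Gamma$. Everything follows. Consider case (I).

For $\theta\leq\frac12$ we have $a'=0$ and $h=Y_\theta>0$. So $v^-=0$ and $w^->0$ there. There is $c_3>0$, independent of the choice of $a$, such that at every point with $\theta=\frac12$
$$\int_{-1}^0KJY_\theta\,dt\geq c_3,\qquad\int_0^1KJY_\theta\,dt\geq c_3 .$$
This holds because $Y_\theta\geq b'-C_0\chi'>0$, $|Y_y|\leq C_0$, and the motion of $\theta$ does not depend on $a$.

Let $H=1+\max_{\widehat\Gamma}|Y|$, the maximum being taken over the slab. It does not depend on $a$ either. Let $T$ be the time that $\theta$ needs to go from $\frac12$ to $\theta_*$. Choose $\theta_*$ so close to $1$ that
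\begin{equation}\label{e.delay}
2He^{-T}<c_3/2,
\end{equation}
and then fix $a_0$. There are now constants $c_4,C_1>0$, independent of $\eps$, such that for $\frac12\leq\theta\leq1$
\begin{equation}\label{e.err}
\int_0^\infty KJ|\eta a'|\,dt\leq C_1\eps,\qquad w^+\leq C_1\eps,\qquad v^+\geq c_4\eps .
\end{equation}
The first bound holds because $J(t)=O(e^{-\nu t})$ uniformly in this range. The second follows from the first and $Y_\theta\geq0$. The third holds because $v^+/\eps$ is a positive continuous function of $\theta$ alone.

Take $\eps$ small enough that $C_1\eps\leq c_3/2$. At points with $\theta=\frac12$ we get
$$w^-\geq c_3,\qquad w^+\leq-c_3/2 .$$
If $z$ is the image of such a point $z_0$ at a time $t\geq0$, then, with $K$ and $J$ computed from $z_0$,
$$K(t)J(t)\,w^-(z)=w^-(z_0)+\int_0^tKJh\geq c_3-C_1\eps>0 .$$
The difference $w^--w^+$ is the integral of $KJh$ over the whole orbit. Moving the base point along the orbit multiplies it by a positive factor. It is positive at $\theta=\frac12$, hence everywhere. This proves (a).

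We turn to (b). At points of $\widehat\Gamma$ with $\theta\geq\frac12$ we have $Y=b+\frac34\geq\frac18$. So $\tilde Y\geq\frac1{10}$ there for small $\eps$. The first inequality of (b) follows, since $aw^->0$, and $v^-$ is zero for $\theta\leq\frac12$ and non-positive for $\theta\geq\frac12$.

For $\theta\geq\frac12$, the second inequality follows from \eqref{e.err} and $0\leq a\leq\eps$:
$$aw^+-\tilde Yv^+\leq C_1\eps^2-c_4\eps/10<0 .$$

Finally let $z\in\widehat\Gamma$ have $0<\theta\leq\frac12$. Here $a=\eps$, and $|\tilde Y|\leq H$ for small $\eps$. Let $z_0$ be the point of its orbit with $\theta=\frac12$, reached at time $t\geq0$. Before that time $a'=0$ and $h>0$. Also $K(t)\geq e^{-t}$. Hence
$$v^+(z)=e^{-t}J(t)\,v^+(z_0),\qquad w^+(z)\leq K(t)J(t)\,w^+(z_0)\leq-e^{-t}J(t)\,c_3/2 .$$
Along the orbit of $z_0$ we have $J\,dt=d\theta/G(\frac12)$, and $a'$ vanishes until time $T$. So
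$$v^+(z_0)\leq\frac{e^{-T}}{G(\frac12)}\int_{\theta_*}^1|a'|\,d\theta=\frac\pi\nu\,\eps e^{-T}\leq2\eps e^{-T}.$$
By \eqref{e.delay}, at $z$ we obtain
$$aw^+-\tilde Yv^+\leq\eps e^{-t}J(t)\big(-c_3/2+2He^{-T}\big)<0 . \qedhere$$
\end{proof}

\subsection{The invariant splitting}

Choose continuous functions $\gamma^s<0<\gamma^u$ of $\theta$, of period $2$, such that
$$(\gamma^s,\gamma^u)=\big(-\tfrac12,\,2\big)\text{ near even integers},\qquad(\gamma^s,\gamma^u)=\big(-C_0-1,\,\tfrac34\big)\text{ near odd ones}.$$
We apply Theorem \ref{t.ss} to the two linear flows $\exp(-\int_0^t\gamma^u)\Phi_t$ and $\exp(-\int_0^t\gamma^s)\Phi_t$. Let $E^{cs}$ and $E^u$ be the forward and backward bounded vectors of the first. Let $E^s$ and $E^{cu}$ be those of the second.

All minimal sets lie in the tori. There the system \eqref{e.lin} is triangular, and the diagonal rates of $(\delta x,\delta\tilde y,\delta\theta)$ are
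$$(1,-1,\nu)\ \text{ at }\theta=0,\qquad\qquad(1,Y_y,-\nu)\ \text{ at }\theta=1 .$$
In both cases exactly one rate is above $\gamma^u$, exactly one is below $\gamma^s$, and all are uniformly separated from $\gamma^s$ and $\gamma^u$. So both linear flows are hyperbolic over the tori, with $\dim E^{cs}=2$ and $\dim E^s=1$. Moreover
\begin{equation}\label{e.tori}
\begin{aligned}
&E^{cs}=\{\delta\theta=0\},&&E^s=\R\,(0,1,0)&&\text{at }\theta=0,\\
&E^{cu}=\{\delta\theta=0\},&&E^u=\R\,(1,0,0)&&\text{at }\theta=1 .
\end{aligned}
\end{equation}

For $\theta<1$ the orbit tends to $\theta=0$ in the past, and $K(t)$ is comparable to $e^t$ as $t\to-\infty$. A vector of $E^u$ is $O(e^{2t})$ in the past, so $e^{-t}\delta x\to0$ and $K\delta\tilde y\to0$. A vector of $E^{cu}$ is $O(e^{-t/2})$, so $K\delta\tilde y\to0$. Integrating \eqref{e.int} gives
\begin{equation}\label{e.past}
E^u\subset\R\,(v^-,w^-,1),\qquad E^{cu}\subset\{\delta\tilde y=w^-\delta\theta\}\qquad(\theta<1).
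\end{equation}

For $\theta>0$ the orbit tends to $\theta=1$ in the future. A vector of $E^{cs}$ is $O(e^{3t/4})$, so $e^{-t}\delta x\to0$. A vector of $E^s$ is $O(e^{-(C_0+1)t})$, so in addition $K\delta\tilde y\to0$. Hence
\begin{equation}\label{e.future}
E^s\subset\R\,(v^+,w^+,1),\qquad E^{cs}\subset\{\delta x=v^+\delta\theta\}\qquad(\theta>0).
\end{equation}

By Lemma \ref{l.signs}(a), $v^-\neq v^+$ and $w^-\neq w^+$ for $0<\theta<1$. So $E^u\cap E^{cs}=0$ and $E^s\cap E^{cu}=0$ there as well. Theorem \ref{t.ss} gives continuous invariant splittings
$$E=E^u\oplus E^{cs}=E^s\oplus E^{cu},$$
and the inclusions in \eqref{e.past} and \eqref{e.future} are equalities.

The growth rates of $E^u$ and $E^{cs}$ lie uniformly on opposite sides of $\gamma^u>0$. Those of $E^s$ and $E^{cu}$ lie uniformly on opposite sides of $\gamma^s<0$. So the model is partially hyperbolic, with $E^c=E^{cs}\cap E^{cu}$. The statements about $E^u$ on the tori follow from \eqref{e.tori} and \eqref{e.past}.

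\subsection{The curve is positive}

At a point of $\widehat\Gamma$ with $0<\theta<1$, formulas \eqref{e.past} and \eqref{e.future} and Lemma \ref{l.signs} give
\begin{align*}
\omega(\Pi^u\partial_\theta)&=\frac{v^+}{v^+-v^-}\,(aw^--\tilde Yv^-)>0,\\
\omega(\Pi^s\partial_\theta)&=\frac{w^-}{w^--w^+}\,(aw^+-\tilde Yv^+)<0 .
\end{align*}

Neither quantity vanishes at the ends of the slab. For this we must check that $\partial_\theta$ lies outside $E^{cs}$ and $E^{cu}$, and that $\omega$ is non-zero on $E^u$ and $E^s$.

At $\theta=0$, we have $\partial_\theta\notin E^{cs}$ by \eqref{e.tori}, and $\partial_\theta\notin E^{cu}$ because $w^->0$. The form $\omega$ is non-zero on $E^u$ by Lemma \ref{l.signs}(b), and on $E^s$ because $a\neq0$.

At $\theta=1$, we have $\partial_\theta\notin E^{cu}$ by \eqref{e.tori}, and $\partial_\theta\notin E^{cs}$ because $v^+>0$. The form $\omega$ is non-zero on $E^s$ by Lemma \ref{l.signs}(b), and on $E^u$ because $\tilde Y\neq0$.

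This applies to every slab. So the two quantities in \eqref{e.pos} are continuous and nowhere zero on the connected set $\widehat\Gamma$. Their signs are those found in the original slab $0\leq\theta\leq1$, where no reflection was made. This proves \eqref{e.pos}. \qed

\section{The manifolds obtained}

We end with two remarks on the slope \eqref{e.slope}. They are not used above.

\begin{remark}\label{r.seifert}
For $B=\Id$ and $q=1+nk$, the slope \eqref{e.slope} identifies $M$ with a $k$-fold fiberwise cover of the unit tangent bundle of the torus with one cone point of order $q$. In particular $M$ carries a lifted geodesic flow, as one expects from \cite[Theorem C]{FP}.
\end{remark}

\begin{remark}
Any matrix $A$ can be used for Theorem A. For $B=A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, the manifold $M$ is the surgery of slope $\pm n/(1+nk)$ on the figure-eight knot. By \cite[Theorem A]{FP} it then carries an Anosov flow. This disagrees with the statement in \cite[Theorem 1.2]{Yu} that no non-integer surgery on this knot carries one. We therefore indicate how to see such a flow without our construction.

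Start from the lifted geodesic flow of Remark \ref{r.seifert}. Take two simple closed geodesics of the base that meet once. They have periodic lifts which are isotopic to curves in two different levels of $(\mathbb T^2\setminus\{0\})\times S^1$. Their weak stable framings are the level framings, because the weak stable foliation is transverse to the Seifert fibers. Goodman--Fried surgeries \cite{Go,Fr} of coefficients $1$ and $-1$ on these orbits compose the monodromy with two Dehn twists of opposite signs, and do not change the filling slope. The new monodromy is conjugate to $A$, so the resulting Anosov flow lives on $M$.
\end{remark}

\end{document}
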